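\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amssymb,amsmath}

\newenvironment{proof}{\begin{trivlist}\item[]{\it
Proof.}}{\hfill$\square$\end{trivlist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\y}{\hat{y}}
\newcommand{\vt}{\vartheta}
\newcommand{\wt}{\widetilde}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Mod}{\mathrm{Mod}^{\pm}}
\newcommand{\Conf}{\mathrm{Conf}}

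\begin{document}

\title{Automorphisms of very general character varieties\\ come from the surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $G$ be a simply connected simple group of any rank, and let $S$ be a surface with at least two punctures (at least four in genus zero). We prove that every algebraic automorphism of the $G$-character variety of $S$ with very general boundary monodromy is the product of a mapping class and a twist by a central character.
\end{abstract}

\section*{Introduction}

In all that follows, $G$ is a simply connected simple complex algebraic group of rank $r$, with maximal torus $T$, centre $Z$, simple roots $\alpha_i$ and fundamental weights $\varpi_i$. The surface $S$ is obtained from a closed connected oriented surface $\overline S$ by removing a finite set $\PP$ of at least two points, and of at least four if $\overline S$ is a sphere. We fix $t=(t_p)\in T^{\PP}$ which is \emph{very general}, in the sense that the numbers $\varpi_i(t_p)$ are algebraically independent over $\Q$.

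If $\gamma_p$ is a positive loop around $p$, the relative character variety is
$$X_t:=\{\rho:\pi_1(S)\to G\mid \rho(\gamma_p)\mbox{ is conjugate to }t_p\mbox{ for all }p\}/\!\!/G.$$
It has some visible symmetries. A representation can be multiplied by a character in $H^1(\overline S,Z)$. The group $\Mod(S)$ of isotopy classes of homeomorphisms that fix each puncture also acts, provided that we follow an orientation reversing class by the Chevalley involution of $G$, which inverts $T$.

For $G=SL_2$, one knows in important cases that such symmetries are the only ones. For the four-punctured sphere this goes back to El'-Huti, \cite{eh}; see also Cantat and Loray, \cite{cl}. March\'e and Simon, \cite{ms}, proved the corresponding statement for closed surfaces of genus at least three. These proofs use cubic surfaces, or multicurves and measured laminations, and so are tied to rank one. As far as we know, the problem has remained open in higher rank. We solve it here for every $G$, by showing that
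$$\Aut(X_t)\;\cong\;H^1(\overline S,Z)\rtimes \Mod(S).$$
The automorphisms are not assumed to respect a symplectic or a cluster structure. Closed surfaces, once-punctured surfaces, the three-punctured sphere and special values of $t$ are not treated.

One ingredient resembles the way in which Launois and Lenagan, \cite{ll}, prove that $O_q(G)$ is a unique factorisation domain (UFD): they invert finitely many prime eigenvectors of a torus, reach a ring that is easy to understand, and return by Nagata's Lemma. We use the commutative form of this argument twice. First, it provides a UFD to which all automorphisms of $X_t$ lift. Secondly, we read it backwards: a Laurent polynomial ring that is a localisation of a UFD singles out finitely many primes. This lets us lift coordinate systems to finite covers of $S$, where their members can be recognised. The other main tools are the coordinates of Fock, Goncharov and Shen, \cite{fg,gs1,gs2}, and theta functions, \cite{ghkk,cmmm}. As in \cite{ms}, we begin with valuations and end with the rigidity of a simplicial complex attached to $S$. Coverings of scattering diagrams were studied earlier in \cite{zhou,cmq}.

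\section{Upper cluster algebras and local systems}

\subsection{Upper cluster algebras}

A \emph{seed} consists of a finite set $I$ of vertices, an integer matrix $B=(b_{kl})_{k,l\in I}$, positive integers $d_k$ with $d_kb_{kl}=-d_lb_{lk}$, and monomials $y_k$ in a Laurent polynomial ring $\Lambda$ over $\Q$. Two vertices $k,l$ are \emph{adjacent} if $b_{kl}\neq0$. We set
$$L:=\Lambda[A_k^{\pm1}\mid k\in I],\qquad \y_k:=y_k\prod_l A_l^{b_{lk}},\qquad A_k^*:=\frac{1+\y_k}{A_k}\prod_l A_l^{\max(-b_{lk},0)}.$$
All our seeds have \emph{full rank}; that is, the $\y_k$ are multiplicatively independent. By \cite{bfz}, the upper cluster algebra is then
$$\U=\bigcap_{k\in I}V_k,\qquad\mbox{where } V_k:=\Lambda[A_k,\,A_k^*,\,A_l^{\pm1}\mid l\neq k].$$
Note that $V_k=\U[A_l^{-1}\mid l\neq k]$. Given an embedding $\Lambda\hookrightarrow\C$, we write $\U_\C:=\U\otimes_\Lambda\C$. By flatness, this is the intersection of the $V_k\otimes_\Lambda\C$. If the $k$th column of $B$ is nonzero, then $V_k$ is smooth over $\Lambda$, and $\Omega:=\bigwedge_k dA_k/A_k$ is a nowhere vanishing relative volume form on it.

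The next lemma is known; see \cite{gls,ckq}. Its proof has the same pattern as \cite{ll}.

\begin{lemma}\label{ufd}
If the columns of $B$ are primitive vectors, then $\U$ and $\U_\C$ are UFDs in which the $A_k$ are pairwise non-associate primes. Their units are those of $\Lambda$ and $\C$, respectively.
\end{lemma}

\begin{proof}
The binomial $1+\y_k$ is irreducible, so $A_k$ is prime in $V_k$. It is a unit in every other $V_l$, so $A_kV_k\cap\U=A_k\U$, and $A_k$ is prime in the Krull domain $\U$. Inverting these primes gives $L$, and Nagata's Lemma applies. A unit of $\U$ is a unit of $L$ in which no $A_k$ occurs. The same argument works for $\U_\C$.
\end{proof}

\subsection{Theta functions}

Put $\langle n,m\rangle:=\sum_k d_kn_km_k$ and $|n|:=\sum_k n_k$. For $0\neq n\in\N^I$, let $\partial_n$ be the $\Lambda$-linear derivation with $\partial_n(A^m)=\langle n,m\rangle\,\y^nA^m$. The exponentials of the series $\sum c_n\partial_n$ form a group $\GG$. It acts on the completion of $L$ with respect to the $\y_k$, and it preserves $\Omega$. The \emph{support} of $\exp(\sum c_n\partial_n)$ is $\{n\mid c_n\neq0\}$.

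A point $Q\in\R^I$ is \emph{generic} if $\langle n,Q\rangle\neq0$ for all $0\neq n\in\N^I$. In this case, let $\GG_Q^{\pm}$ be the subgroup of elements supported where $\pm\langle n,Q\rangle>0$. Every element of $\GG$ has a unique factorisation in $\GG_Q^+\GG_Q^-$.

Gross, Hacking, Keel and Kontsevich, \cite[Section 1]{ghkk}, attach a scattering diagram to the seed. Its walls are cones in hyperplanes $n^\perp\subset\R^I$, finitely many for each value of $|n|$. Crossing a wall from the side $\langle n,\cdot\rangle>0$ acts by
\begin{equation}\label{wall}
A^m\longmapsto A^m(1+\y^n)^{c\langle n,m\rangle},\qquad\mbox{where } c>0\mbox{ and } c\langle n,\Z^I\rangle\subseteq\Z .
\end{equation}
The composite $\iota_Q\in\GG$ of the crossings along a path from the positive orthant to a generic point $Q$ depends only on $Q$. We write $\iota_-$ when $Q$ is in the negative orthant. Travelling along the line $Q+\R(1,\dots,1)$ shows that
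\begin{equation}\label{fact}
\iota_Q\in\GG_Q^-\qquad\mbox{and}\qquad\iota_-\iota_Q^{-1}\in\GG_Q^+ .
\end{equation}
These two conditions determine $\iota_Q$.

The seed has a \emph{reddening sequence} if the negative orthant is the chamber of a cluster. This property is invariant under mutation, \cite{muller,qin}. Each $u\in\R^I$ defines a \emph{monomial valuation}, $u(\sum c_mA^m):=\min_{c_m\neq0}\sum_k u_km_k$. The first three parts of the next theorem come from \cite{ghkk} (see also \cite[Appendix A]{qin}), and the last one from \cite[Theorems 1.1 and 1.4]{cmmm}.

\begin{theorem}\label{theta}
Suppose that the seed has a reddening sequence. Then $\U$ has a $\Lambda$-basis of theta functions $\vt_m=A^mF_m(\y)$, for $m\in\Z^I$, where $F_m$ is a polynomial. Up to units, it contains all cluster variables. Moreover, the following hold.
\begin{enumerate}
\item For generic $Q$, the series $A^{-m}\iota_Q(\vt_m)$ in the $\y_k$ has constant term $1$ and coefficients in $\N$. It is a polynomial when $\iota_Q=\iota_-$.
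\item If the set of variables occurring in $F_m$ splits into two parts with no adjacency between them, then $F_m$ is the product of its restrictions to the two parts.
\item $\vt_m\vt_{m'}=\sum_n c_n\,y^n\vt_{m+m'+Bn}$, where $c_n\in\N$ is the coefficient of $A^{m+m'}\y^n$ in $\iota_Q(\vt_m\vt_{m'})$, for generic $Q$ close to $m+m'+Bn$.
\item After any specialisation $\Lambda\to\C$, the $\vt_m$ are linearly independent, and $u(\sum c_m\vt_m)=\min_{c_m\neq0}u(\vt_m)$ for all finite sums and all monomial valuations $u$.
\end{enumerate}
\end{theorem}

Part (2) is immediate from the construction: setting some $\y_k$ equal to zero gives the polynomial for the remaining vertices, and the diagram of a disconnected seed is a product. Part (4) is stated in \cite{cmmm} for integral $u$, and extends by homogeneity and continuity.

\subsection{Coordinates on moduli of local systems}\label{coord}

Let $\B$ be the flag variety and let $\A:=G/N$ be the variety of decorated flags, where $N$ is a maximal unipotent subgroup. The ring $O(\A)$ is a UFD graded by the dominant weights. Write $\lambda^*:=-w_0\lambda$. A nonzero homogeneous $G$-invariant on $\A^2$ has degree $(\lambda,\lambda^*)$, and is determined by $\lambda$ up to a scalar. We write $\Delta_i$ for the one with $\lambda=\varpi_i$. It is prime, and two flags are opposite exactly when no $\Delta_i$ vanishes.

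For a polygon $\Pi$, let $\Conf(\Pi)$ be the variety of $G$-orbits of families of decorated flags, one at each corner, in which consecutive flags are opposite. A triangulation of $\Pi$, with a corner and a reduced word for $w_0$ chosen in each triangle, determines a seed, which we call \emph{standard}. We need the following facts, for which we refer to \cite{fg,gs2} and, for the last two assertions of (2), to \cite{bfz,sw,ios}.

\begin{proposition}\label{polygon}
\begin{enumerate}
\item Each edge carries the $r$ variables $\Delta_i$, and those on the boundary of $\Pi$ generate $\Lambda$. The other variables are \emph{inner} variables of triangles. Each of them lies in $O(\A^3)^G$ and spans its homogeneous component.
\item The standard seeds of $\Pi$ have full rank and are mutation equivalent. They have reddening sequences, and $O(\Conf(\Pi))=\U\otimes_\Q\C$.
\item The $\y_k$ depend only on the underlying flags. If $k$ lies on a diagonal, then rescaling $\y_k$ alone moves the flags on one side of the diagonal by a nontrivial one-parameter subgroup that fixes the flags at its two ends.
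\item Let $r\geq2$. The inner vertices of a triangle form a nonempty connected set, and their columns are primitive. For $k$ on a side, the entries $b_{lk}$ with $l$ inner have greatest common divisor $1$. For each $j$, the invariant of degree $(\varpi_j,\varpi_j,(2\varpi_j-\alpha_j)^*)$ is an inner variable of some standard seed.
\end{enumerate}
\end{proposition}

(An inner variable has degree $(\varpi_i,\lambda,\mu)$, up to order, with $\mu^*-\lambda$ an extremal weight of $V(\varpi_i)$; this gives the multiplicity one statement. The last two claims in (4) are seen from a reduced word that begins with the relevant simple reflection, since the greatest common divisor is unchanged by mutation.)

An ideal triangulation of $S$ is \emph{good} if it has no self-folded triangle; equivalently, every puncture has valence at least two. Since $S$ has at least four triangles, no two of them have the same three sides, and at most one pair of sides of a quadrilateral is identified. We fix one good triangulation $\T_0$ as follows. In genus zero, start from the tetrahedron. In genus $h\geq1$, start from a $4h$-gon with opposite sides glued, coned from its centre. Then insert the remaining punctures one by one, each dividing a triangle into three. In $\T_0$ all valences are at least three, and every triangle has a corner whose puncture differs from those at its other two corners.

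Gluing standard seeds of triangles along a good triangulation gives a matrix $B$, and functions $\y_k$ that are birational coordinates on the moduli space $\X$ of $G/Z$-local systems on $S$ with an invariant flag at each puncture, \cite{fg,gs2}. The matrix $B$ is connected and has primitive columns. For $r\geq2$ this follows from Proposition \ref{polygon}(4). For $r=1$ it follows from the formula $\y_k=ac/bd$, where $a,b,c,d$ are the sides of the quadrilateral around $k$.

Let $C$ be the birational involution of $\X$ that replaces each flag by the opposite invariant flag and then applies the diagram automorphism $*$ of $G$. Goncharov and Shen proved that $C$ is the cluster Donaldson--Thomas transformation, in \cite{gs1} for type $A$ and in \cite{gs2} in general. In our notation, this reads as follows.

\begin{theorem}[Goncharov--Shen]\label{dt}
The matrix $B$ has a reddening sequence, and $\iota_-^{-1}(\y_k^{-1})=C^*(\y_k)$ for all $k$.
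\end{theorem}

These references use twisted local systems. A trivialisation of the tangent bundle of $S$ turns these into ordinary local systems and multiplies each $t_p$ by a central element. We suppress this harmless change.

\section{Every automorphism of $X_t$ comes from $S$}

The proof has five steps, each of which occupies a subsection.
\begin{enumerate}
\item The Cox ring $R$ of $X_t$ is an upper cluster algebra, and an automorphism of $X_t$ lifts to an automorphism $\sigma$ of $R$.
\item The image of a cluster under $\sigma$ consists of theta functions and defines a chamber of the scattering diagram. We do not know at this stage that the chamber can be reached by mutations.
\item Nevertheless, unique factorisation lifts it to suitable finite covers of $S$.
\item In a large cover, degrees force the images of the edge variables to belong to disjoint simple arcs. This produces a homeomorphism of $S$.
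\item Up to a central twist, this homeomorphism induces the given automorphism.
\end{enumerate}

\subsection{The Cox ring of $X_t$ is an upper cluster algebra}

Set
$$Y_t:=\{(\rho,(h_p))\in\mathrm{Hom}(\pi_1(S),G)\times G^{\PP}\mid\rho(\gamma_p)=h_pt_ph_p^{-1}\}/G,\qquad R:=O(Y_t).$$
As $\pi_1(S)$ is free, these varieties form a smooth variety $Y$, defined over $\Q$, when $t$ runs through the regular elements. Thus its geometric generic fibre $Y_t$ is smooth and affine. The torus $T^\PP$ acts by right multiplication on the $h_p$, with quotient $X_t$. So a homogeneous element of $R$ has a \emph{degree}, which consists of one weight for each puncture.

An ideal vertex $x$ of the universal cover of $S$ is a coset $\delta\langle\gamma_p\rangle$. It carries the decorated flag $\xi_x:=\rho(\delta)h_pN$, defined up to powers of $t_p$. Hence a homogeneous invariant of finitely many $\xi_x$ gives an element of $R$, defined up to a monomial in $t$. In this way a good triangulation gives variables $A_k\in R$, and $\y_k=y_k\prod A_l^{b_{lk}}$ for monomials $y_k$ in $\Lambda:=\Q[\varpi_i(t_p)^{\pm1}]\subset\C$. We call this a \emph{standard seed of $S$}. It has full rank because $Y\to\X$ is dominant.

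The covering argument in the next proof follows \cite{shen,ios}.

\begin{proposition}\label{RU}
For every standard seed of $S$, one has $R=\U_\C$.
\end{proposition}

\begin{proof}
For an edge $e$, let $Y_e\subseteq Y_t$ be the open set on which the flags at the ends of every edge other than $e$ are opposite. We claim that the $Y_e$ cover $Y_t$ up to codimension two. It suffices to check this on the stack of $G$-local systems with invariant flags, since $Y$ is a torus bundle over an open part of it. This stack is glued from copies of $\B^3/G$, one for each triangle $\tau$, along copies of $\B^2/G$. Prescribe on each edge $e$ an orbit in $\B^2$, of codimension $c_e$. The conditions on any two sides of a triangle are independent. So the resulting stratum has codimension at least
$$\sum_\tau\Big(\sum_{e\subset\tau}c_e-\min_{e\subset\tau}c_e\Big)-\sum_ec_e=\sum_{j\geq1}(E_j-H_j),$$
where $E_j$ counts the edges with $c_e\geq j$, and $H_j$ counts the triangles with three such sides. We have $3H_j\leq2E_j$. Also $H_1=0$ if $E_1=2$, and $H_1\leq1$ if $E_1=3$. Hence the codimension is at least two when $E_1\geq2$, as claimed.

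A pair of opposite decorated flags has trivial stabiliser, and its orbit is determined by the $\Delta_i$. Thus $O(Y_e)$ is the tensor product of the rings $O(\Conf(\Pi))$ over their common boundary variables, where $\Pi$ runs through the quadrilateral around $e$ and the remaining triangles. By Proposition \ref{polygon}(2) and Theorem \ref{theta}, each factor is a finite intersection of rings $V_k$ and is free over its boundary variables. If two sides of the quadrilateral are identified, the identification cuts out a slice for the action of $T$ at a corner lying on just one of them, so these properties persist. By flatness, and because the binomials $1+\y_k$ are coprime, $O(Y_e)$ is the intersection of the rings $V_k\otimes_\Lambda\C$ of $S$ for which $k$ is inner or lies on $e$. Now intersect over all $e$.
\end{proof}

Upper cluster algebras were first interpreted as Cox rings in \cite{ghk}.

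\begin{corollary}\label{cox}
The ring $R$ is a UFD with $R^*=\C^*$. Every automorphism of $X_t$ extends to an automorphism $\sigma$ of $R$ that acts on degrees by an automorphism of the lattice that they generate.
\end{corollary}

\begin{proof}
The first assertion is Lemma \ref{ufd}. No $\rho$ takes values in a proper parabolic subgroup, since a character of that subgroup would give a multiplicative relation among the $\varpi_i(t_p)$. So $T^\PP$ has finite stabilisers on $Y_t$, and $X_t$ is a geometric quotient. Modulo its kernel, $T^\PP$ acts freely on the torus of a standard seed and on the adjacent cluster tori, because it acts on them by translations. These tori cover $Y_t$ up to codimension two. By \cite[Section 1.6]{adhl}, the class group of $X_t$ is the lattice of degrees, and
$$R\cong\bigoplus_{D\in K}H^0(X_t,O(D))$$
for any group $K$ of Weil divisors that maps isomorphically onto the class group. An automorphism of $X_t$ carries one such $K$ to another, and so lifts to $R$.
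\end{proof}

From now on, $\sigma$ denotes such a lift.

\subsection{Charts are chambers}

A monomial valuation $u$ is \emph{irrational} if the $u_k$ are linearly independent over $\Q$.

\begin{lemma}\label{val}
Let $u$ be an extension of an irrational monomial valuation to a finite extension of the field of rational functions in the $A_k$. Suppose that elements $f_k$ of this extension satisfy $\bigwedge df_k/f_k=c\,\Omega$ for a constant $c\neq0$. Then $u$ is an irrational monomial valuation in the variables $f_k$.
\end{lemma}

\begin{proof}
Embed the valued field in the algebraically closed field of generalised power series in the $A_k$ with rational exponents. If $f_k$ has leading exponent $m_k$, then $f_k^{-1}A_l\,\partial f_k/\partial A_l$ equals $(m_k)_l$ plus terms of positive value. Hence $\det(m_k)=c\neq0$, and distinct monomials in the $f_k$ have distinct values.
\end{proof}

A \emph{chart} of $\U_\C$ is a family of $|I|$ elements $a_k\in\U_\C$ such that $\U_\C[a_k^{-1}]=\C[a_k^{\pm1}]$, with all the $a_k$ inverted, and $\bigwedge da_k/a_k\in\C^*\Omega$.

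\begin{proposition}\label{chart}
Suppose that the seed has a reddening sequence, and let $(a_k)$ be a chart. There is a basis $(g_k)$ of $\Z^I$, spanning a cone $\CC$, with the following properties.
\begin{enumerate}
\item $a_k\in\C^*\vt_{g_k}$, and $\vt_m\vt_{m'}=\vt_{m+m'}$ for all $m,m'\in\CC\cap\Z^I$.
\item The element $\iota:=\iota_Q$ is the same for all generic $Q$ in the interior of $\CC$. It sends $\vt_{g_k}$ to $A^{g_k}$, and it is an isomorphism from $\U[\vt_{g_k}^{-1}]$ onto $L$.
\item If the chart contains a scalar multiple of $A_l$, then no $F_{g_k}$ involves $\y_l$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{val}, the $A_k$ and the $a_k$ have the same irrational monomial valuations. Let $a$ be a product of $a_k$'s, and let $\vt_m$ occur in its expansion. By Theorem \ref{theta}(4), all these valuations are nonnegative on $\vt_m/a$. This is a Laurent polynomial in the $a_k$, so it is constant. Thus every such $a$ is a scalar multiple of a theta function.

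If $\vt_m$ and $\vt_{m'}$ arise in this way, then Theorem \ref{theta}(3) gives $\vt_m\vt_{m'}=c\,\vt_{m+m'}$, where $c=\sum_{Bn=0}c_ny^n$ and $c_0=1$. No specialisation of $\Lambda$ kills $c$, by Theorem \ref{theta}(4). So $c$ is a monomial, and $c=1$. This defines the $g_k$. They are linearly independent because the $a_k$ are algebraically independent. Let $M^+$ be the monoid that they generate.

Let $Q$ be a generic interior point of $\CC$, and let $m\in M^+$. Suppose that $A^m\y^n$ occurs in $\iota_Q(\vt_m)$, with $n\neq0$. It then occurs for all generic points of an open cone around $Q$. Choose $m'\in M^+$ with $m+m'+Bn$ in this cone. Theorem \ref{theta}(1) and (3) give $c_n>0$ in the product $\vt_m\vt_{m'}$, a contradiction. So $\iota_Q(\vt_m)=A^m$ for $m\in M^+$, and this determines $\iota_Q$.

Now let $m\in\Z^I$ be arbitrary. Both $\vt_m$ and $\iota_-(\vt_m)$ are Laurent polynomials. By (\ref{fact}), the function $\langle n,Q\rangle$ is therefore bounded above and below on the terms $A^m\y^n$ of $\iota(\vt_m)$. As this holds for a spanning set of points $Q$, there are finitely many terms, and $\iota(\U)\subseteq L$. Each $A_l$ is a Laurent polynomial in the $\vt_{g_k}$ over the fraction field of $\Lambda$. Applying $\iota$ shows that the $g_k$ generate $\Z^I$. This proves (1) and (2).

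In the situation of (3), the element $\iota$ fixes $A_l$. So $n_l=0$ on the support of $\iota$, and $\vt_{g_k}=\iota^{-1}(A^{g_k})$ gives the claim.
\end{proof}

The form $\Omega$ of any standard seed vanishes nowhere on $Y_t$, and $R^*=\C^*$. So if $(A_k)$ is a standard seed of $S$, then $(\sigma(A_k))$ is a chart with respect to this or any other standard seed. The corresponding $\vt_{g_k}$ are prime in $R$. They are prime in $\U$ too, because a member of a $\Lambda$-basis has no proper factor in $\Lambda$.

\begin{lemma}\label{facet}
Expand the chart $(\sigma(A_k))$ in a standard seed with data $B'$, $\y'$. For each $l$, there is an integer vector $c_l\neq0$ such that
$$\iota(\sigma(\y_l))=(\y')^{c_l},\qquad B'c_l=\sum_kb_{kl}\,g_k,\qquad\langle c_l,g_k\rangle=0\ \mbox{ for }k\neq l.$$
\end{lemma}

\begin{proof}
Replacing $\sigma(A_l)$ by $\sigma(A_l^*)$ gives a second chart, whose cone shares a facet with $\CC$. The exchange relation shows that $\iota(\sigma(A_l^*))$ has exactly two terms, with ratio $\iota(\sigma(\y_l))$. In particular, the two cones lie on opposite sides of the facet. Cross the facet at a general point. By (\ref{wall}) and Theorem \ref{theta}(1), $\iota(\sigma(A_l^*))$ is a monomial times a product of binomials $1+(\y')^n$, with each $n$ normal to the facet. There can be only one such binomial, and we take $c_l=\pm n$. Comparing exponents gives the formula for $B'c_l$.
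\end{proof}

\begin{proposition}\label{sign}
The automorphism $\sigma$ multiplies all degrees by one sign $\varepsilon$. If the chart $(\sigma(A_k))$ is expanded in the seed $(A_k)$ itself, then $\langle n,g_k\rangle=\varepsilon\,d_kn_k$ for all $n\in\ker B$.
\end{proposition}

\begin{proof}
The matrix with entries $\langle c_k,Bc_l\rangle=\langle c_k,g_k\rangle b_{kl}$ is skew-symmetric. As $B$ is connected, $\langle c_k,g_k\rangle=\varepsilon d_k$ for a single $\varepsilon\in\Q^*$. If $n\in\Z^I$ and $Bn=0$, then $\y^n$ is a scalar, so it is fixed by $\sigma$. Hence $\y^{\sum n_lc_l}=\y^n$ in $R$. Since $t$ is very general and the seed has full rank, $\sum n_lc_l=n$. Pairing with $g_k$ gives the stated formula.

It follows that $g_k$ is congruent to $\varepsilon$ times the $k$th unit vector modulo $B\Q^I$. As the $\y_l$ have degree zero, $\deg\sigma(A_k)=\varepsilon\deg A_k$. Finally, $\varepsilon=\pm1$ by Corollary \ref{cox}.
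\end{proof}

An orientation reversing class acts through the Chevalley involution, which inverts the action of $T^\PP$ on $Y_t$. So it has $\varepsilon=-1$. After composing with such a class if necessary, \emph{we assume from now on that $\sigma$ preserves degrees}.

\subsection{Charts lift to finite covers}

Fix a standard seed of $S$, and expand the chart $(\sigma(A_k))$ in it. We keep the notation $g_k$, $\CC$, $\iota$. Write $\iota(A_k)=A_kP_k(\y)$. Choose a prime number $\ell$ larger than the degree and the sum of the coefficients of every $P_k$.

Let $\wt S\to S$ be a connected Galois cover whose group $\Gamma$ is a finite $\ell$-group. The triangulation and the choices in its triangles lift to $\wt S$, and give a matrix $\wt B$ on a set $\wt I$ with a free action of $\Gamma$. We make this a seed by taking the $y_k$ to be independent variables, and we mark the associated objects with a tilde. Lemma \ref{ufd} and Theorems \ref{theta} and \ref{dt} apply to this seed.

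Let $\pi:\wt L\to L$ send each $A_k$ and $y_k$ to the one below it. We also write $\pi:\Z^{\wt I}\to\Z^I$ for summation over the fibres. Then $\pi\wt B=B\pi$. Two lifts of a vertex $k$ are never adjacent. Mutating at all of them gives a cluster that $\pi$ sends to the cluster mutated at $k$, up to monomials in the other variables. Hence $\pi(\wt\U)\subseteq\U$.

A $\Gamma$-invariant element $\kappa\in\wt\GG$ induces an element $\pi(\kappa)\in\GG$ with $\pi\circ\kappa=\pi(\kappa)\circ\pi$. On logarithms, $\sum_{\gamma\in\Gamma}\partial_{\gamma n}$ is sent to $\partial_{\pi n}$. For $Q\in\R^I$, let $\wt Q\in\R^{\wt I}$ be its pullback, so that $\langle n,\wt Q\rangle=\langle\pi n,Q\rangle$. If $Q$ is generic, then so is $\wt Q$.

\begin{lemma}\label{push}
There is a $\Gamma$-invariant $\wt\iota\in\wt\GG$ with $\pi(\wt\iota)=\iota$ and with the following property. If $Q$ is any interior point of $\CC$, then $\wt\iota_{Q'}=\wt\iota$ for all generic $Q'\in\R^{\wt I}$ near $\wt Q$.
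\end{lemma}

\begin{proof}
The involution $C$ commutes with pulling back local systems. By Theorem \ref{dt}, the element $\zeta:=\pi(\wt\iota_-)\iota_-^{-1}$ fixes every $\y_k$, so its support lies in $\ker B$. Let $Q$ be a generic interior point of $\CC$. Proposition \ref{sign}, with $\varepsilon=1$, shows that $\zeta\in\GG^+_Q$. Hence
$$\pi(\wt\iota_-)=(\zeta\,\iota_-\iota^{-1})\,\iota$$
is the factorisation in $\GG_Q^+\GG_Q^-$. The two factors of $\wt\iota_-$ at $\wt Q$ are $\Gamma$-invariant, by uniqueness, and $\pi$ sends them into $\GG_Q^+$ and $\GG_Q^-$. So $\pi(\wt\iota_{\wt Q})=\iota$.

Let $Q_1,Q_2$ be two such points, with $Q_1-Q_2$ in the open positive orthant. On the way from $\wt Q_1$ to $\wt Q_2$, every wall is crossed from its positive side. If the resulting $\Gamma$-invariant product were nontrivial, the lowest term of its logarithm would be a positive combination of the $\partial_n$, by (\ref{wall}). Its image under $\pi$ would then be nontrivial, which is false. Any two generic interior points are joined by a chain of such pairs, so $\wt\iota:=\wt\iota_{\wt Q}$ does not depend on $Q$.

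Finally, let $Q$ be any interior point. Apply (\ref{fact}) at generic points whose coordinates are all slightly larger, or all slightly smaller, than those of $Q$. We get $\delta>0$ such that $\langle n,\wt Q\rangle\leq-\delta|n|$ on the support of $\wt\iota$, and $\langle n,\wt Q\rangle\geq\delta|n|$ on the support of $\wt\iota_-\wt\iota^{\,-1}$. So $\wt\iota$ satisfies (\ref{fact}) at every generic $Q'$ near $\wt Q$.
\end{proof}

\begin{lemma}\label{local}
One has $\wt\iota(\wt\U)\subseteq\wt L$, and $\wt L$ is a localisation of $\wt\iota(\wt\U)$.
\end{lemma}

\begin{proof}
The series $\wt\iota(A_k)$ and $\wt\iota(A_k^*)$ have nonnegative coefficients, and their images under $\pi$ lie in $\iota(\U)\subseteq L$. So they are finite. Write $\wt\iota(A_k)=A_k\wt P_k(\y)$, for $k\in\wt I$.

We first show that the $\wt P_k$ are pairwise coprime. The nonconstant $P_k$ are irreducible and distinct, because $\iota$ is a localisation and the $A_k$ are non-associate primes. By positivity, $\pi$ preserves the total degree of $\wt P_k$, and therefore that of each of its factors. So $\wt P_k$ is $1$ or irreducible. Suppose that $\wt P_k=\wt P_l\neq1$ with $k\neq l$. Then $l=\gamma k$ for some $\gamma\neq1$, and $\wt P_k$ is invariant under a subgroup of order $\ell$. A nonconstant monomial of $\wt P_k$ has either $\ell$ translates under this subgroup or degree at least $\ell$. Both contradict the choice of $\ell$.

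Thus a height one prime $\mathfrak p$ of $\wt L$ contains at most one $\wt\iota(A_k)$, and so
\begin{equation}\label{Vk}
\wt\iota(\wt V_k)\subseteq\wt L_{\mathfrak p}\quad\mbox{for some }k.
\end{equation}
Intersecting over $\mathfrak p$ gives $\wt\iota(\wt\U)\subseteq\wt L$.

Next, we show that the fraction field $K'$ of $\wt L$ equals the fraction field $K$ of $\wt\iota(\wt\U)$. The extension is finite, as the transcendence degrees agree. For this paragraph, count the $y_k$ among the variables. Choose an irrational monomial valuation $u$ of $K'$ with $u(\y_k)>0$ for all $k$. Then $u(\wt\iota(\vt_m))=u(A^m)$. So $u|_K$ is monomial in the $\wt\iota(A_k)$ and $y_k$, and has the same value group and residue field as $u$. Let $u'$ be any extension of $u|_K$ to $K'$. Since $\wt\iota$ preserves the volume form, Lemma \ref{val} shows that $u'$ is monomial in the $A_k$ and $y_k$. As $A^m$ occurs in $\wt\iota(\vt_m)$, we obtain
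$$u'(A^m)\geq u'(\wt\iota(\vt_m))=u(A^m)\qquad\mbox{for all }m\in\Z^{\wt I}.$$
Using both $m$ and $-m$, we get $u'=u$. There is no defect in residue characteristic zero, so the fundamental equality gives $[K':K]=1$.

The inclusion (\ref{Vk}) is therefore birational. It matches two nowhere vanishing volume forms, so it is \'etale at $\mathfrak p$, and hence a local isomorphism. Thus every $\wt L_{\mathfrak p}$ is the local ring of the UFD $\wt\iota(\wt\U)$ at a prime element. Their intersection $\wt L$ is obtained by inverting all the other prime elements.
\end{proof}

\begin{proposition}\label{lift}
There is a $\Gamma$-stable family of prime theta functions in $\wt\U$ that is a chart of $\wt\U_\C$ and whose image under $\pi$ is $\{\vt_{g_k}\mid k\in I\}$.
\end{proposition}

\begin{proof}
Let $\wt a_j$ be the primes inverted in Lemma \ref{local}, normalised so that $\wt\iota(\wt a_j)=A^{\wt g_j}$. By unique factorisation, they freely generate the units of the localisation modulo the units of $\wt\U$. So the $\wt g_j$ form a basis of $\Z^{\wt I}$, permuted by $\Gamma$, and the $\wt a_j$ form a chart. Let $\wt\CC$ be the cone spanned by this basis. Then $A^m\in\wt\iota(\wt\U)$ exactly when $m\in\wt\CC$. In this case $A^m=\wt\iota(\vt_m)$, by Proposition \ref{chart}(1) and comparison of leading terms.

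The number of $\Gamma$-orbits on the basis is the rank of the invariant sublattice, which is $|I|$. So the vectors $\pi\wt g_j$, one for each orbit, form a basis of $\Z^I$. They span the cone $\CC_1:=\{Q\mid\wt Q\in\wt\CC\}$. Since $\pi(\wt a_j)\in\U$ and $\iota(\pi(\wt a_j))=A^{\pi\wt g_j}$, and since the $\vt_{g_k}$ are non-associate primes, we have $\CC_1\subseteq\CC$. It remains to prove equality, for then the two bases coincide.

If $\CC_1\neq\CC$, some lattice point on the boundary of $\CC_1$ is interior to $\CC$. Its pullback $m_0$ lies on the boundary of $\wt\CC$. Choose $m\in\Z^{\wt I}$ such that $sm_0+m\notin\wt\CC$ for all $s\in\N$, and write
$$\wt\iota(\vt_{sm_0}\vt_m)=A^{sm_0}\,\wt\iota(\vt_m)=\sum_nc_n\,y^nA^{sm_0+m+\wt Bn}.$$
This is a finite sum with $c_0=1$, and the $c_n$ do not depend on $s$. For large $s$, all the exponents lie in an open cone around $m_0$ on which $\wt\iota_{Q'}=\wt\iota$, by Lemma \ref{push}. By Theorem \ref{theta}(3), the product $\vt_{sm_0}\vt_m$ equals $\sum_nc_ny^n\vt_{sm_0+m+\wt Bn}$ plus further nonnegative terms. Apply $\wt\iota$ and compare with the display. Positivity forces $\wt\iota(\vt_{sm_0+m})=A^{sm_0+m}$. So $sm_0+m\in\wt\CC$, a contradiction.
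\end{proof}

\subsection{$\sigma$ permutes the arcs}

We say that a polygon made of triangles of the universal cover \emph{embeds} in $S$ or $\wt S$ if distinct triangles and distinct edges have distinct images. Its corners may be identified.

\begin{lemma}\label{support}
Let $\vt_m$ be a prime element of $\U$ or $\wt\U$, other than an $A_k$. The set $J$ of vertices $k$ for which $\y_k$ occurs in $F_m$ is nonempty and connected. If $J$ lies in the interior of an embedded polygon $\Pi$, then $A^mF_m(\y)$, read in the variables of $\Pi$, is a regular homogeneous invariant of the decorated flags at the corners of $\Pi$.
\end{lemma}

\begin{proof}
As $\vt_m$ remains prime in the Laurent polynomial ring, the first claim follows from Theorem \ref{theta}(2). Let $k\notin J$. Modulo $A_k$, the only relation among the other variables is $1+\y_k=0$. By full rank, this relation does not kill the coefficient of the lowest power of $A_k$ in $\vt_m$. So the exponent of this power is the order of $\vt_m$ along $A_k$, which is zero.

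Hence $f:=A^mF_m(\y)$ involves only variables of $\Pi$, and has no boundary variable in its denominator. It remains Laurent after mutation at any interior vertex, so $f\in O(\Conf(\Pi))$. Thus $f$ becomes regular on the product of copies of $\A$ after multiplication by a monomial in the interior variables, and also after multiplication by a monomial in the boundary variables. A boundary variable is prime, and it divides no interior variable, since otherwise one variable of a triangle would divide another in $R$. So $f$ is regular.
\end{proof}

A pair of distinct ideal vertices $x,y$ of the universal cover is a \emph{chord}, and its image $\alpha$ in $S$ is an \emph{arc}. Let $\D_\alpha$ be the set of functions $\Delta_i(\xi_x,\xi_y)\in R$, for $1\leq i\leq r$, taken up to scalars. For an ideal triangulation $\T$, set $\D_\T:=\bigcup_{\alpha\in\T}\D_\alpha$.

\begin{proposition}\label{triang}
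If $\T$ is good, then $\sigma(\D_\T)=\D_{\T'}$ for some good triangulation $\T'$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{lift} to a standard seed on $\T$. By positivity, the polynomial $F_{\wt g_j}$ has the same degree and the same sum of coefficients as the polynomial $F_{g_k}$ below it. So the number of its variables is bounded independently of the cover. The dual graph of $\T$ is a deformation retract of $S$, and a free group is residually a finite $\ell$-group. We may therefore choose $\wt S$ so that its dual graph has no short cycles. Then all polygons up to any prescribed size embed in $\wt S$.

By Lemma \ref{support}, each $\wt a_j$ is given by a regular homogeneous invariant $f$ on a polygon of bounded size. (This is trivially so if $\wt a_j$ is an $A_k$.) The element $\sigma(A_k)$ below it is a scalar multiple of $f$ evaluated on the $\xi_x$. The degree $\lambda_x$ of $f$ at each corner $x$ is dominant. The sum of the $\lambda_x$ over the corners above a puncture $p$ is the degree of $\sigma(A_k)$ at $p$, which is that of $A_k$.

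Now let $A_k$ be an edge variable. Then $\sum_x\lambda_x=\varpi_i+\varpi_i^*$ for some $i$. An invariant of one decorated flag is constant. So $f$ depends on exactly two corners $x,y$, with degrees $\varpi_i$ and $\varpi_i^*$, and $f$ is a scalar multiple of $\Delta_i(\xi_x,\xi_y)$. In this way the edge variables give a set of chords. It is stable under $\pi_1(S)$, because the chart $(\wt a_j)$ is $\Gamma$-stable.

Suppose that two of these chords cross. Say they belong to $\wt a$ and $\wt a'$, with invariants $\Delta_i(\xi_x,\xi_y)$ and $\Delta_j(\xi_z,\xi_w)$. Their two polygons lie in one polygon $\Pi$ of bounded size, which embeds in $\wt S$. Mutate inside $\Pi$ to a standard seed that has $xy$ as a diagonal. Up to a unit, $\wt a$ is a variable $A_k$ of the new seed. Indeed, both are theta functions and give the same function on $\Pi$, which determines their index because $\Pi$ has full rank. By Proposition \ref{chart}(3), in the new seed $\Delta_j(\xi_z,\xi_w)$ is a monomial times a polynomial in the $\y_l$ with $l\neq k$. So, starting from a general configuration, it never vanishes as $\y_k$ is rescaled.

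By Proposition \ref{polygon}(3), this means that $s\mapsto\Delta_j(\eta(s)\xi_z,\xi_w)$ has no zero in $\C^*$, for a nontrivial one-parameter subgroup $\eta$ and general $\xi_z,\xi_w$. However, $\eta$ has at least two weights on $V(\varpi_j)$. Each contributes a nonzero term to this Laurent polynomial, since the orbit of a highest weight vector spans the module. This is a contradiction.

So the resulting arcs are simple, and any two are equal or disjoint. There are at most $|\T|$ of them, each carries at most $r$ functions, and $\sigma(\D_\T)$ has $r|\T|$ elements. Hence $\sigma(\D_\T)=\D_{\T'}$ for an ideal triangulation $\T'$. The degrees at $p$ of the members of $\D_{\T'}$ add up to $\sum_i\varpi_i$ times the valence of $p$. So $\T'$ has the same valences as $\T$, and is good.
\end{proof}

\begin{lemma}\label{distinct}
If $\alpha\neq\beta$ are simple arcs, then $\D_\alpha\cap\D_\beta=\emptyset$.
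\end{lemma}

\begin{proof}
Arc functions lie in $L$. If two of them are proportional in $R$, their ratio does not depend on the $A_k$. Specialise to $t=1$, and restrict to decorated Teichm\"uller space by means of the principal homomorphism $SL_2\to G$, as in \cite{fg}. The two functions become nonzero multiples of positive powers of the lambda lengths of $\alpha$ and $\beta$. In a triangulation that contains $\alpha$, let the lambda length of $\alpha$ tend to $0$ and keep the others fixed. The lambda length of $\beta$ then stays bounded away from $0$: it tends to infinity if $\beta$ crosses $\alpha$, and otherwise we can take $\beta$ to be an edge. So the ratio is not constant.
\end{proof}

Suppose that a simple arc $\alpha$ joins $p$ to a different puncture $q$. Let $o(\alpha,p)$ be the loop at $q$ that encloses $\alpha$, and so bounds a monogon containing $p$. A simple arc is \emph{ordinary} if it is not of this form. Any set of disjoint ordinary arcs lies in a good triangulation: complete it to a triangulation, and flip the loops $o(\alpha,p)$ one at a time.

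\begin{proposition}\label{homeo}
There is $\phi\in\Mod(S)$ such that $\sigma(\D_\alpha)=\D_{\phi(\alpha)}$ for all ordinary arcs $\alpha$.
\end{proposition}

\begin{proof}
Every ordinary arc $\alpha$ lies in a good triangulation $\T$ whose flip $\T_1$ at $\alpha$ is also good. If $\alpha$ is a loop, any good $\T$ will do, since the base of a loop has valence at least four. Otherwise, use the image of $\T_0$ under a homeomorphism that takes one of its edges to $\alpha$.

Thus $\sigma(\D_\alpha)=\D_{\T'}\setminus\D_{\T_1'}$, by Proposition \ref{triang} and Lemma \ref{distinct}. This set has $r$ elements, so it is $\D_{\alpha'}$ for one ordinary arc $\alpha'$. The map $\alpha\mapsto\alpha'$ is injective. It preserves disjointness by Proposition \ref{triang}, and it preserves endpoints because $\sigma$ preserves degrees.

Extend it by $o(\alpha,p)\mapsto o(\alpha',p)$. An ordinary arc $\beta\neq\alpha$ misses $o(\alpha,p)$ exactly when it misses $\alpha$ and does not end at $p$. Two distinct loops $o(\alpha,p)$ and $o(\beta,q)$ are disjoint exactly when $\alpha$ and $\beta$ are disjoint, $\beta$ does not end at $p$, and $\alpha$ does not end at $q$. So the extension is an injective simplicial self-map of the arc complex. Irmak and McCarthy, \cite{im}, proved that every such map is induced by a homeomorphism. This one fixes each puncture, since it preserves the base of every loop.
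\end{proof}

\subsection{$\sigma$ comes from $S$}

Put $t':=t$ if $\phi$ preserves the orientation, and $t':=t^{-1}$ otherwise. Transport by $\phi$, \emph{without} the Chevalley involution, gives a degree-preserving isomorphism $\phi_*:O(Y_{t'})\to R$. Then $\psi:=\phi_*^{-1}\sigma$ preserves degrees, and sends $\D_\alpha$ to $\D_\alpha$ for every ordinary arc. We use the same letters for corresponding functions on $Y_t$ and $Y_{t'}$.

\begin{lemma}\label{scalar}
For a standard seed on $\T_0$, one has $\psi(A_k)\in\C^*A_k$ for all $k$.
\end{lemma}

\begin{proof}
If $r=1$, every $A_k$ is the only variable on its edge, and we are done. Let $r\geq2$.

Expand the chart $(\sigma(A_k))$ in a standard seed on $\phi(\T_0)$, with matrix $B'$. The chart contains all the edge variables of this seed. Let $k$ be an inner vertex of a triangle $\tau$ of $\T_0$. By Proposition \ref{chart}(3) and Lemma \ref{support}, $\sigma(A_k)$ is a regular homogeneous invariant on a single triangle $\tau(k)$ of $\phi(\T_0)$, and $g_k$ is supported on that triangle.

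Since the $g_l$ form a basis, those attached to a given triangle span its inner coordinates modulo the edge coordinates. Hence the vector $c_k$ of Lemma \ref{facet} is supported on the inner vertices of $\tau(k)$. So $\sum_lb_{lk}g_l=B'c_k$ is supported on $\tau(k)$. It follows that $\tau(l)=\tau(k)$ for each inner vertex $l$ adjacent to $k$, and that $\phi(e)$ is a side of $\tau(k)$ whenever $e$ carries a vertex adjacent to $k$. By Proposition \ref{polygon}(4), the triangles $\tau(k)$ and $\phi(\tau)$ have the same three sides, so they are equal.

We now grade the functions on $\tau$ by triples $(\lambda,\mu,\nu)$, one weight for each corner. We have shown that, for every standard seed, $\psi$ sends the variables of $\tau$ to homogeneous elements of $O(\A^3)^G$, and sends each inner $\y_k$ to an element of degree zero. The degrees of the variables span a space of dimension $3r$, because $T^3$ acts on $\Conf(\tau)$ with finite generic stabiliser. There are $3r$ side variables, and the seed of $\tau$ has full rank. So the inner $\y_k$ span the monomials of degree zero rationally. Hence $\psi$ acts on these triples by a linear map $\Theta$.

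Order the corners so that the puncture at the third differs from those at the first two. As $\psi$ preserves the degree at each puncture, $\Theta$ preserves $\nu$ and $\lambda+\mu$. As $\psi$ also preserves the set of variables on each side, $\Theta$ fixes $(\varpi_i,0,\varpi_i^*)$ and $(0,\varpi_i,\varpi_i^*)$. Therefore
$$\Theta(\lambda,\mu,\nu)=(\lambda+\theta(\beta),\,\mu-\theta(\beta),\,\nu),\qquad\beta:=\lambda+\mu-\nu^*,$$
for a linear map $\theta$. Apply this to the inner variable of degree $(\varpi_j,\varpi_j,(2\varpi_j-\alpha_j)^*)$, for which $\beta=\alpha_j$. Its image has dominant degrees, so $\theta(\alpha_j)\in\{0,\pm\varpi_j\}$. If $\theta(\alpha_j)\neq0$, the image is a nonzero invariant of two flags of degree $(2\varpi_j,(2\varpi_j-\alpha_j)^*)$, which is impossible. So $\Theta$ is the identity, and Proposition \ref{polygon}(1) finishes the proof.
\end{proof}

\begin{theorem}\label{main}
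The natural map $H^1(\overline S,Z)\rtimes\Mod(S)\to\Aut(X_t)$ is an isomorphism.
\end{theorem}

\begin{proof}
By Lemma \ref{scalar}, we have $\psi(\y_k)=\kappa_k\y_k$ with $\kappa_k\in\C^*$. If $\kappa_k\neq1$, some linear combination of $A_k^*$ and $\psi(A_k^*)$ is a Laurent monomial with $A_k$ in its denominator. This is not regular, so $\psi(\y_k)=\y_k$ for all $k$.

The $\y_k$ are birational coordinates on $\X$, so $\psi$ does not change the $G/Z$-local system with flags attached to a general point. In particular, $t'\equiv t$ modulo $Z$, which forces $\phi$ to preserve the orientation. Thus $\psi$ induces an automorphism of $X_t$ that sends a general $\rho$ to $\chi\rho$, for some $\chi:\pi_1(S)\to Z$. There are finitely many such characters and $X_t$ is irreducible, so one $\chi$ works for all $\rho$. As $\chi(\gamma_p)t_p$ is conjugate to $t_p$, we have $\chi(\gamma_p)=1$; that is, $\chi\in H^1(\overline S,Z)$. This proves surjectivity.

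Suppose that $(\chi,\phi)$ acts trivially on $X_t$. Its natural lift to $R$ then acts trivially on the class group, so $\phi$ preserves the orientation. The lift also fixes the divisor of each arc function. By Lemma \ref{distinct}, $\phi$ fixes every edge of $\T_0$. It fixes the punctures as well, so it is trivial. If $\chi\neq1$, then $\chi(\gamma)\neq1$ for a member $\gamma$ of a free basis of $\pi_1(S)$. As $t$ is very general, $\rho(\gamma)$ is not conjugate to $\chi(\gamma)\rho(\gamma)$ for general $\rho\in X_t$. Hence $\chi=1$.
\end{proof}

The theorem has a consequence in which no genericity assumption appears.

\begin{corollary}
The automorphisms of the full character variety $\mathrm{Hom}(\pi_1(S),G)/\!\!/G$ that fix every regular class function of every $\rho(\gamma_p)$ form the group $H^1(\overline S,Z)\rtimes\Mod(S)$.
\end{corollary}

\begin{proof}
Such an automorphism preserves each very general $X_t$, and agrees there with an element of this countable group. The union of these fibres is not contained in countably many proper closed subsets. So one element of the group agrees with the automorphism on a dense set, and hence everywhere.
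\end{proof}

For $G=SL_2$ and the four-punctured sphere, the group in Theorem \ref{main} is $\Z/2*\Z/2*\Z/2$, and one recovers the description in \cite{eh,cl} of the automorphisms of a very general cubic surface of Markov type.

\end{document}
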